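\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{A short proof of strong multiplicity one for the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent The Selberg class $\mathcal S$, introduced in \cite{Se}, is an
axiomatic model for the $L$-functions of arithmetic. Its members are the
functions $F$ of $s=\sigma+it$ with the following four properties.

\smallskip
\noindent $\bullet$ For $\sigma>1$ one has $F(s)=\sum_{n\ge1}a_F(n)n^{-s}$,
where $a_F(1)=1$ and the Ramanujan bound $a_F(n)\ll_\epsilon n^\epsilon$ holds
for each $\epsilon>0$.

\noindent $\bullet$ For some integer $m_F\ge0$, the function $(s-1)^{m_F}F(s)$
is entire of finite order.

\noindent $\bullet$ For suitable parameters $Q_F>0$, $\lambda_j>0$,
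$\re\mu_j\ge0$ and $|\omega_F|=1$, the completed function
\[
\Phi_F(s)=Q_F^s\,\Gamma_F(s)F(s),\qquad
\Gamma_F(s)=\prod_{j=1}^{r}\Gamma(\lambda_js+\mu_j),
\]
satisfies $\Phi_F(s)=\omega_F\overline{\Phi_F(1-\bar s)}$. The degree of $F$ is
$d_F=2\sum_j\lambda_j$.

\noindent $\bullet$ There are coefficients $b_F(n)$, supported on prime powers
and $\ll n^{\vartheta}$ with some $\vartheta<\frac12$, such that
$\log F(s)=\sum_{n\ge2}b_F(n)\Lambda(n)/(n^s\log n)$ for large $\sigma$.
\smallskip

The strong multiplicity one conjecture asserts that $F,G\in\mathcal S$ are
equal as soon as $a_F(p)=a_G(p)$ outside a finite set of primes. Earlier results
have needed extra information, usually about squares of primes. M.R. Murty and
V.K. Murty \cite{MM} assumed that the coefficients also agree at $p^2$ for all
large $p$, and J. Kaczorowski and A. Perelli \cite{KP2} assumed that
$a_F(p^2)-a_G(p^2)$ is bounded on average. K. Soundararajan \cite{So} allowed an
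exceptional set of primes as in \eqref{thin} below. He proved that then
$d_F=d_G$, and that $F=G$ provided
\begin{equation}\label{old}
\sum_{p\le e^x}\frac{|a_F(p^2)-a_G(p^2)|^2}{p}\log p
\ll\exp\Big(\frac{x}{\log x\,(\log\log x)^5}\Big).
\end{equation}
By refining the test function in that argument, M. Farmer \cite{Fa} showed that
it is enough to have the bound $\ll_\epsilon\exp(\epsilon x/\log x)$ in
\eqref{old} for every $\epsilon>0$. He also gave a variant with a hypothesis on
the zeros instead.

This note gives a shorter proof of Soundararajan's theorem. The proof makes no
use of \eqref{old}, and so it establishes the conjecture as well.

\begin{theorem}
Let $F,G\in\mathcal S$, and assume that for some $\delta>0$
\begin{equation}\label{thin}
\#\{p\le x:\ a_F(p)\ne a_G(p)\}\ll x^{\frac12-\delta}.
\end{equation}
Then $F=G$. In particular $d_F=d_G$.
\end{theorem}

The idea is that a count of zeros is an integer. Count the zeros of
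$\Phi_F/\Phi_G$, with poles counted negatively, at heights between $t$ and
$t+\tau$, and subtract the same count between $t-\tau$ and $t$. On average over
$t$, the explicit formula places this integer within $O(\tau^4)$ of a
trigonometric polynomial whose mean square is $O(\tau^4)$. Since integers
satisfy $|k|\le k^2$, the mean modulus of the polynomial is $O(\tau^4)$ too. But
if $F\ne G$, one of its coefficients has size $\asymp\tau^2$, and this is
impossible for small $\tau$.

From \cite{So} we take the cancellation of the zeros off the critical line, and
the plan of averaging the difference of two explicit formulae against $m^{it}$.
In \cite{So} and \cite{Fa} the sum over zeros is made \emph{small} for most $t$.
That calls for a specially constructed test function, the removal of a
neighbourhood of each zero, and a separate proof that the degrees agree. None of
these is needed to make the sum \emph{nearly an integer}. Integrality of
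multiplicities is also among the axioms of A.R. Booker, whose multiplicity one
theorem \cite[Theorem~1.6]{Bo} covers the case where the series for $\log(F/G)$
converges absolutely at $s=\frac12$. The comparison of zero counts of two
$L$-functions in short intervals goes back to work on distinct zeros by
A. Fujii \cite{Fu} and by E. Bombieri and A. Perelli \cite{BP}. Our last step is
modelled on the familiar fact that an integer-valued function with enough
Sobolev regularity is constant; see H. Brezis \cite{Br}.

\begin{corollary}
Let $\chi_1,\dots,\chi_k$ be primitive Dirichlet characters, and let
$\delta>0$. If $F\in\mathcal S$ has $a_F(p)=\chi_1(p)+\dots+\chi_k(p)$ for all
but $O(x^{\frac12-\delta})$ of the primes $p\le x$, then
$F(s)=L(s,\chi_1)\cdots L(s,\chi_k)$.
\end{corollary}

This is the Theorem with $G$ equal to the product, which lies in $\mathcal S$.
The case $k=1$ was obtained in \cite{So} from the classification of the elements
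of degree one \cite{KP1}, which is no longer required.

\medskip
The rest of the note proves the Theorem. Implied constants may depend on $F$,
$G$, $\delta$ and a fixed cutoff function $\varphi$. Any other dependence is
shown by a subscript. Set
\[
w(n)=\frac{(b_F(n)-b_G(n))\Lambda(n)}{\sqrt n},
\]
so that our task is to show that $w$ vanishes identically. We first check that
\begin{equation}\label{w}
w(p^2)\ll_\epsilon p^{-1+\epsilon},\qquad\text{and}\qquad
\sideset{}{'}\sum_{n}|w(n)|\log n<\infty,
\end{equation}
where the dash means that squares of primes are omitted. We have
$b_F(p)=a_F(p)$, and in general $b_F(p^k)$ is a polynomial in
$a_F(p),\dots,a_F(p^k)$ that depends only on $k$. Hence
$w(p^k)\ll_{k,\epsilon}p^{-k/2+\epsilon}$. This gives the first estimate. It
also shows that the terms $n=p^k$ of the series have a finite sum for each fixed
$k\ge3$ and, by \eqref{thin}, for $k=1$. Finally, $w(n)\log n\ll n^{-\eta}$ with
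$\eta=\frac12(\frac12-\vartheta)>0$, so all the terms with $k\ge2/\eta$ together
contribute $\ll\sum_pp^{-2}$.

Two classical facts about a single element $F\in\mathcal S$ will be used. The
first is the Riemann--von Mangoldt formula (see \cite{Se}): for $T\ge2$, the
number of zeros of $\Phi_F$ with imaginary part in $[-T,T]$ is
$\frac{d_F}{\pi}T\log T+O(T)$, counted with multiplicity. This shows, in
particular, that $F$ determines $d_F$. The second is the explicit formula (see
\cite[Proposition~2.1]{RS}, and \cite[Examples~1.4]{Bo} for the class
$\mathcal S$). If $g\in C_c^\infty(\mathbb R)$ satisfies
$g(-u)=\overline{g(u)}$, and $h(z)=\int_{\mathbb R}g(u)e^{izu}\,du$, then
\begin{equation}\label{weil}
\sum_{z\in\mathbb C}\big(\ord_{s=\frac12+iz}\Phi_F\big)\,h(z)
=\frac1{2\pi}\int_{\mathbb R}h(x)\Psi_F(x)\,dx
-2\re\sum_{n\ge2}\frac{b_F(n)\Lambda(n)}{\sqrt n}\,g(\log n).
\end{equation}
Here poles have negative order, and
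$\Psi_F(x)=2\log Q_F+2\re\frac{\Gamma_F'}{\Gamma_F}(\frac12+ix)$. Stirling's
formula gives $\Psi_F'(x)\ll1/(1+|x|)$.

By \eqref{w}, the series
$\frac{G'}{G}(s)-\frac{F'}{F}(s)=\sum_nw(n)n^{\frac12-s}$ converges absolutely
for $\sigma>\frac12$. Therefore $\Phi_F/\Phi_G$ has no zeros or poles in that
half-plane, and by the functional equations it has none in $\sigma<\frac12$. For
real $\gamma$ let $\nu(\gamma)\in\mathbb Z$ be its order at $\frac12+i\gamma$.
Then
\begin{equation}\label{count}
\sum_{|\gamma|\le T}|\nu(\gamma)|\ll T\log T\qquad(T\ge2).
\end{equation}
For real $t$, use the test function $g(u)e^{-itu}$ in \eqref{weil}, and take the
difference of the formulae for $F$ and $G$. With $\Psi=\Psi_F-\Psi_G$, the
result is
\begin{equation}\label{explicit}
\sum_{\gamma\in\mathbb R}\nu(\gamma)h(\gamma-t)=H(t)-D(t),
\end{equation}
where
\[
H(t)=\frac1{2\pi}\int_{\mathbb R}h(x)\Psi(t+x)\,dx,\qquad
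D(t)=2\re\sum_{n\ge2}\alpha(n)n^{-it},\qquad \alpha(n)=w(n)g(\log n).
\]

We come to the choice of test function. Let $0<\tau<1$ and $T\ge3$, and put
\[
L=\tau^{-4}\log T,\qquad f=\mathbf 1_{(0,\tau)}-\mathbf 1_{(-\tau,0)}.
\]
Fix any smooth even $\varphi:\mathbb R\to[0,1]$ that is supported in $[-1,1]$
and equals $1$ near $0$. Then
$K(y)=\frac1{2\pi}\int_{\mathbb R}\varphi(u)e^{iyu}\,du$ is a Schwartz function
of integral $1$. We smooth $f$ at scale $1/L$, taking
\[
h(x)=\int_{\mathbb R}f\Big(x-\frac yL\Big)K(y)\,dy,\qquad
g(u)=\frac1{2\pi}\int_{\mathbb R}h(x)e^{-ixu}\,dx
=\frac{1-\cos\tau u}{\pi iu}\,\varphi\Big(\frac uL\Big).
\]
This pair is admissible in \eqref{weil}. The function $g$ is supported in
$[-L,L]$ and satisfies $|g(u)|\le\tau^2|u|$, and $\int h=0$. Moreover
$f(x-y/L)=f(x)$ whenever $|y|/L$ is less than the distance from $x$ to
$\{0,\pm\tau\}$. The decay of $K$ therefore gives
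\begin{equation}\label{approx}
h(x)-f(x)\ll\sum_{a\in\{0,\pm\tau\}}\frac1{(1+L|x-a|)^3}.
\end{equation}
In particular $h(x)\ll(1+|x|)^{-3}$.

Write $\langle A\rangle=\frac1T\int_T^{2T}A(t)\,dt$, and let $\|x\|$ be the
distance from $x$ to the nearest integer. The symbol $o(1)$ will refer to
$T\to\infty$ with the other parameters fixed. We need three averages of $D$.

The first says that $D$ is nearly integer-valued. Let $T\le t\le2T$. The bound
for $\Psi'$ shows that $\Psi(t+x)-\Psi(t)$ is $\ll|x|/T$ when $|x|\le T/2$, and
is $\ll|x|$ always. Since $\int h=0$,
\[
H(t)\ll\int_{\mathbb R}\frac{|\Psi(t+x)-\Psi(t)|}{(1+|x|)^3}\,dx\ll\frac1T.
\]
The finite sum $\sum_\gamma\nu(\gamma)f(\gamma-t)$ is an integer, so
\eqref{explicit} yields
\[
\|D(t)\|\le\sum_\gamma|\nu(\gamma)|\,|h(\gamma-t)-f(\gamma-t)|+O(1/T).
\]
By \eqref{approx} we have $\int|h-f|\ll1/L$. Hence, by \eqref{count}, the terms
with $|\gamma|\le3T$ contribute $\ll(\log T)/L=\tau^4$ to the average over $t$.
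If $|\gamma|>3T$ then $|\gamma-t|\ge|\gamma|/3$, and by \eqref{approx} and
\eqref{count} these terms contribute
$\ll\sum_{|\gamma|>3T}|\nu(\gamma)||\gamma|^{-3}\ll1/T$. Thus
\begin{equation}\label{near}
\big\langle\,\|D\|\,\big\rangle=O(\tau^4)+o(1).
\end{equation}

The second average is the mean square. From \eqref{w} and
$|g(u)|\le\tau^2|u|$ we get
\begin{equation}\label{alpha}
\sideset{}{'}\sum_n|\alpha(n)|\ll\tau^2,\qquad\text{and}\qquad
\sum_p|\alpha(p^2)|^2\ll\tau^4.
\end{equation}
Also $\alpha(p^2)=0$ unless $p\le X=e^{L/2}=T^{1/(2\tau^4)}$. Taking
$\epsilon=\tau^4/2$ in the bound $w(p^2)\log p\ll_\epsilon p^{-1+\epsilon}$, we
find that
\begin{equation}\label{crude}
\alpha(p^2)\ll_\tau T^{1/4}/p.
\end{equation}
Now expand the square of the sum over prime squares and integrate. Using
\eqref{crude}, and the inequality $\log(q/p)\ge(q-p)/q$ for $p<q$, we obtain
\[
\Big\langle\Big|\sum_p\alpha(p^2)p^{-2it}\Big|^2\Big\rangle
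=\sum_p|\alpha(p^2)|^2
+O_\tau\Big(\frac1{\sqrt T}\sum_{p<q\le X}\frac1{p(q-p)}\Big).
\]
The double sum is at most $(1+\log X)^2\ll L^2$, so the error term is $o(1)$.
Together with \eqref{alpha}, this proves that
\begin{equation}\label{square}
\langle D^2\rangle=O(\tau^4)+o(1).
\end{equation}

The third average recovers a coefficient. Fix an integer $m\ge2$. By
\eqref{alpha} and \eqref{crude} we have $\sum_n|\alpha(n)|\ll_\tau T^{1/4}L$.
The averages $\langle(mn)^{it}\rangle$, and $\langle(m/n)^{it}\rangle$ for
$n\ne m$, are all $\ll_m1/T$. Since $\varphi((\log m)/L)=1$ for large $T$, it
follows that
\begin{equation}\label{coeff}
\langle m^{it}D(t)\rangle=\alpha(m)+o(1)
=w(m)\,\frac{1-\cos(\tau\log m)}{\pi i\log m}+o(1).
\end{equation}

To finish, observe that every real number $x$ satisfies
\[
|x|\le\|x\|+2x^2,
\]
because $|x|=\|x\|$ when $|x|\le\frac12$, and $|x|\le2x^2$ otherwise. As $D$ is
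real-valued,
\[
|\langle m^{it}D(t)\rangle|\le\langle|D|\rangle
\le\big\langle\,\|D\|\,\big\rangle+2\langle D^2\rangle.
\]
Insert \eqref{near}, \eqref{square} and \eqref{coeff}, and let $T\to\infty$.
This leaves
\[
|w(m)|\,\frac{1-\cos(\tau\log m)}{\log m}\ll\tau^4\qquad(0<\tau<1),
\]
with an implied constant independent of $\tau$. Dividing by $\tau^2$ and letting
$\tau\to0$ gives $w(m)=0$. Since $m\ge2$ was arbitrary, $\log F$ and $\log G$
have the same Dirichlet series, and $F=G$. \qed

\end{document}
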